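\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
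\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}

\title{Real roots, tree modules, and abstract representation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the indecomposable representation attached by Kac to a positive real root of a quiver is a tree module, over any field. This answers a question of Ringel for all real roots. We also show that the dimension of its endomorphism algebra does not depend on the field and that it has a unique form over the integers. As an application, real root representations are available in every stable homotopy theory.

The main tool is a canonical filtration with rigid subquotients, which we extract from the conormal space of the orbit. It also yields a desingularization of the orbit closure.
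\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gabriel \cite{Gab72} proved that the indecomposable representations of a Dynkin quiver correspond to the positive roots. Bern\v{s}te\u{\i}n, Gel$'$fand, and Ponomarev \cite{BGP73} explained this by building each of them from a simple representation by means of reflection functors. Their construction is insensitive to the ground field. Groth and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{GS16} showed that it needs no ground field at all: reflection functors for trees exist in every stable derivator, where they are equivalences. This has since been extended to other shapes and to stable $\infty$-categories \cite{GS18,DJW21,San25}. The general problem behind these results is to find out how much of the representation theory of quivers is independent of the coefficients.

Beyond Dynkin type, the place of Gabriel's theorem is taken by that of Kac \cite{Kac80,Kac82}. Over an algebraically closed field $k$, the dimension vectors of the indecomposables are the positive roots, and a positive \emph{real} root $d$ carries exactly one indecomposable $M_d(k)$. Here the functorial approach breaks down. To get from a simple root to $d$ one must in general reflect at vertices which are neither sinks nor sources, and Kac passes these steps by counting over finite fields. The count gives no description of $M_d(k)$. Schofield \cite{Sch92} showed that it is defined over the prime field also in characteristic zero.

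The situation is well understood if $M_d(k)$ has no self-extensions. In that case Crawley-Boevey \cite{CB96} constructed a unique integral form. Ringel \cite{Rin98} proved that $M_d(k)$ is then a \emph{tree module}: in suitable bases its matrices consist of zeros and ones, and the ones form the edges of a tree. He asked whether every positive root is the dimension vector of an indecomposable tree module \cite{Rin02}, and Weist \cite{Wei12} confirmed this for imaginary Schur roots. For a real root there is no freedom in choosing the module. Real root representations with self-extensions have been studied mainly through Ringel's universal extension functors \cite{Rin80}. Wiedemann used them to answer the question for a family of quivers with three vertices \cite{Wie08}, but he also showed that they do not produce all real root representations \cite{Wie09}.

\emph{The purpose of this paper is to extend the theorems of Ringel and Crawley-Boevey to all real roots, and to carry the resulting representations into arbitrary stable homotopy theories.} For a positive real root $d$ of a finite quiver we prove the following.
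\begin{enumerate}
\item Over every field $k$, the representation $M_d(k)$ is a tree module. It is the generic representation admitting a filtration of a certain type, and this gives a desingularization of its orbit closure (Theorem~\ref{thm:main}).
\item The dimension of $\End M_d(k)$ does not depend on $k$ (Theorem~\ref{thm:end}).
\item There is a unique representation by free abelian groups which specializes to $M_d(k)$ for all $k$ (Theorem~\ref{thm:integral}).
\item For every stable $\infty$-category $\cC$, the root $d$ defines an exact functor $\cC\to\cC^Q$ which preserves indecomposability and reflects isomorphism classes (Theorem~\ref{thm:stable}).
\end{enumerate}
We do not settle Ringel's question for imaginary roots which are not Schur roots.

Let us describe the idea. The dual of $\Ext^1(M,M)$ consists of families of linear maps running against the arrows of the quiver, which we call \emph{conormal maps}. Let $J\subseteq M$ be the subrepresentation generated by their images. For any $M$, it turns out that $M/J$ is rigid, that $M$ is the generic extension of $M/J$ by $J$, and that the conormal maps of $J$ are controlled by those of $M$. If the structure maps and the conormal maps of $M$ are jointly nilpotent, we can iterate this until nothing is left. Then $M$ has an open orbit in a linear matrix problem, and a classical reduction algorithm turns open orbits into trees.

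In characteristic zero, joint nilpotency for a real root follows from a dimension count for deformed preprojective algebras, applied to all direct powers of $M$. This count can fail in small characteristic. To get around it, we express the codimension of the orbit through Chern numbers, which do not see the characteristic. This proves (ii), and (ii) allows us to reduce all conormal maps modulo $p$.

The paper is organized as follows. In \S\ref{sec:review} we fix notation. In \S\ref{sec:filtration} we construct the filtration, and in \S\ref{sec:trees} we pass from open orbits to trees. In \S\ref{sec:zero} we treat real roots in characteristic zero, and in \S\ref{sec:sections} we compare different characteristics. The main theorems are assembled in \S\ref{sec:main}, and \S\ref{sec:stable} contains the application to stable homotopy theories.

\section{Review of quiver representations}\label{sec:review}

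Throughout, $Q=(Q_0,Q_1,s,t)$ is a finite quiver without loops. Oriented cycles and multiple arrows are allowed. (Excluding loops is harmless, since the support of a real root contains none.) Representations over a field are finite dimensional. A representation over $\Z$ or $\Z_p$ by free modules of finite rank is called a \textbf{lattice}.

For two representations or lattices $X$ and $Y$, the groups $\Hom(X,Y)$ and $\Ext^1(X,Y)$ are the kernel and the cokernel of
\begin{equation}\label{eq:partial}
\partial\colon\bigoplus_{i\in Q_0}\Hom(X_i,Y_i)\to\bigoplus_{a\in Q_1}\Hom(X_{sa},Y_{ta}),\qquad \partial(g)_a=Y_ag_{sa}-g_{ta}X_a .
\end{equation}
Higher extension groups vanish. We write pushouts and pullbacks of extension classes as compositions. A representation $X$ is \textbf{rigid} if $\Ext^1(X,X)=0$.

For a $Q_0$-graded vector space $V$ we put
\[
R=\bigoplus_a\Hom(V_{sa},V_{ta}),\qquad \fg=\prod_i\End(V_i),\qquad G=\prod_i\GL(V_i).
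\]
Then $R$ is a $\fg$-bimodule, we write $[g,x]=gx-xg$, and the $G$-orbits in $R$ are the isomorphism classes of representations on $V$. The orbit of $x$ has codimension $\dim\Ext^1(x,x)$.

Given bases of the spaces $X_i$, the \textbf{coefficient quiver} of $X$ has the basis vectors as vertices and one edge for each non-zero matrix entry. We call $X$ a \textbf{tree module} if, in suitable bases, all entries are $0$ or $1$ and the coefficient quiver is a tree.

The \textbf{real roots} of $Q$ are the images of the standard basis vectors of $\Z^{Q_0}$ under the Weyl group. They satisfy
\begin{equation}\label{eq:tits}
\sum_i d_i^2-\sum_a d_{sa}d_{ta}=1,
\end{equation}
and in particular their entries have no common divisor. We use the following part of Kac's theorem.

\begin{thm}[{\cite{Kac80,Kac82}}]\label{thm:kac}
Let $d$ be a positive real root and let $k$ be an algebraically closed field. Up to isomorphism there is exactly one indecomposable representation $M_d(k)$ of dimension vector $d$.
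\end{thm}

\begin{lem}\label{lem:absolute}
Let $X$ be an indecomposable representation over any field $k$ whose dimension vector $d$ is a real root. Then $\End(X)$ is the direct sum of $k$ and a nilpotent ideal, and $X$ remains indecomposable over every extension of $k$. Up to isomorphism, $X$ is the only indecomposable of dimension vector $d$ over $k$. Moreover, $\dim\Ext^1(X,X)=\dim\End(X)-1$.
\end{lem}
\begin{proof}
Each $X_i$ is filtered by vector spaces over the residue division algebra of $\End(X)$. The dimension of this algebra thus divides all $d_i$, so it is $1$. This gives the first two claims. Uniqueness follows from Theorem~\ref{thm:kac} and the Noether--Deuring theorem, and the last claim from \eqref{eq:partial} and \eqref{eq:tits}.
\end{proof}

We need an explicit description of the dual of $\Ext^1(X,Y)$. The dual of the target of \eqref{eq:partial} consists of the families $\varphi=(\varphi_a\colon Y_{ta}\to X_{sa})_a$, with pairing $\langle\varphi,\eta\rangle=\sum_a\tr(\varphi_a\eta_a)$. The transpose of $\partial$ is the map $\mu$ given by
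\[
\mu(\varphi)_i=\sum_{sa=i}\varphi_aY_a-\sum_{ta=i}X_a\varphi_a\;\colon\; Y_i\to X_i .
\]

\begin{defn}
A \textbf{conormal map} from $Y$ to $X$ is a family $\varphi$ with $\mu(\varphi)=0$. We write $H(Y,X)$ for the space of conormal maps and put $H(X)=H(X,X)$.
\end{defn}

Thus $H(Y,X)$ is the dual of $\Ext^1(X,Y)$, and $H(X)$ is the conormal space to the orbit of $X$. For $\varphi\in H(Y,X)$ and homomorphisms $f\colon X\to X'$ and $g\colon Y'\to Y$, we have $f\varphi g\in H(Y',X')$ and
\begin{equation}\label{eq:adjoint}
\langle f\varphi g,\eta\rangle=\langle\varphi,g\eta f\rangle\qquad\text{for }\eta\in\Ext^1(X',Y').
\end{equation}
If all $\varphi_a$ take values in a subrepresentation $X''\subseteq X$, then $\varphi\in H(Y,X'')$.

\section{The conormal filtration}\label{sec:filtration}

In this section and the next we work over an arbitrary field $k$. For a representation $M$, let $J(M)$ be the subrepresentation generated by the images of all $\varphi_a$ with $\varphi\in H(M)$. The following proposition is the key to the paper. It holds without any assumption on $M$.

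\begin{prop}\label{prop:key}
Put $J=J(M)$, so that $H(M)=H(M,J)$, and let $u\in\Ext^1(C,J)$ be the class of
\[
0\to J\xrightarrow{\iota}M\xrightarrow{\pi}C\to0.
\]
\begin{enumerate}
\item Every homomorphism $J\to M$ takes values in $J$. In particular, $\End(M)$ preserves $J$.
\item The representation $C$ is rigid, and $\Ext^1(C,J)=\End(J)\,u+u\End(C)$.
\item The space $H(J)$ is spanned by the maps $\varphi\iota b$ with $\varphi\in H(M,J)$ and $b\in\End(J)$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $g\colon J\to M$. For $\varphi\in H(M,J)$ we have $g\varphi\in H(M)$, so $g\varphi$ takes values in $J$. The images of the $\varphi$ generate $J$, and hence $g(J)\subseteq J$.

(ii) The map $\pi^*\colon\Ext^1(C,M)\to\Ext^1(M,M)$ is dual to $H(M)\to H(M,C)$, $\varphi\mapsto\pi\varphi$, which is zero. Therefore the connecting map $\Hom(J,M)\to\Ext^1(C,M)$ is surjective. By (i) this means
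\begin{equation}\label{eq:extCM}
\Ext^1(C,M)=\iota\End(J)\,u .
\end{equation}
So the surjection $\pi_*\colon\Ext^1(C,M)\to\Ext^1(C,C)$ is zero, and $C$ is rigid. The second claim follows from \eqref{eq:extCM}, because the kernel of $\iota_*\colon\Ext^1(C,J)\to\Ext^1(C,M)$ is $u\End(C)$.

(iii) Let $\eta\in\Ext^1(J,J)$ be orthogonal to all $\varphi\iota b$. We have to show that $\eta=0$. Since $H(M,J)$ is the dual of $\Ext^1(J,M)$, formula \eqref{eq:adjoint} gives
\[
\iota b\eta=0\qquad\text{for all }b\in\End(J).
\]
Taking $b=1$, we get $\eta=uf$ for some $f\colon J\to C$. Now let $\varphi\in H(M,J)$ and consider $f\varphi\in H(M,C)$. For all $b$ we have
\[
\langle f\varphi,\iota bu\rangle=\langle\varphi,\iota buf\rangle=\langle\varphi,\iota b\eta\rangle=0 .
\]
By \eqref{eq:extCM} it follows that $f\varphi=0$. As the images of the $\varphi$ generate $J$, we conclude that $f=0$ and $\eta=0$.
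\end{proof}

We regard the structure maps $M_a$ and the components $\varphi_a$ of all $\varphi\in H(M)$ as endomorphisms of the total space $\bigoplus_iM_i$. A \textbf{word} for $M$ is a non-empty product of such endomorphisms. Different factors may come from different conormal maps.

\begin{defn}
A representation $M$ is \textbf{strongly nilpotent} if all sufficiently long words for $M$ vanish.
\end{defn}

\begin{lem}\label{lem:descend}
If $M\neq0$ is strongly nilpotent, then $J(M)$ is a proper subrepresentation and is again strongly nilpotent.
\end{lem}
\begin{proof}
The words span a nilpotent algebra $B$, and $J(M)\subseteq BM\neq M$.

For the second claim, by Proposition~\ref{prop:key}(iii) it suffices to consider words for $J=J(M)$ whose conormal factors are components of maps $\varphi\iota b$. An endomorphism $b$ of $J$ commutes with the structure maps, and $b\varphi'\in H(M,J)$ for each $\varphi'\in H(M,J)$. So each $b$ can be moved to the right and absorbed into the next conormal factor, if there is one. The result is a word for $M$ of the same length, restricted to $J$ and precomposed with an endomorphism of $J$. It vanishes if the length is large.
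\end{proof}

For a strongly nilpotent $M$, the rule $J_0=M$, $J_{j+1}=J(J_j)$ thus defines a filtration
\[
M=J_0\supset J_1\supset\dots\supset J_m=0,
\]
the \textbf{conormal filtration}. By Proposition~\ref{prop:key} it is preserved by $\End(M)$ and its subquotients are rigid.

\begin{eg}
Let $Q$ have arrows $a\colon1\to2$ and $b\colon2\to1$. The representation $M$ for the real root $(2,1)$ has a basis $v_1\xrightarrow{a}v_2\xrightarrow{b}v_3$. The space $H(M)$ is spanned by the map $\varphi$ with $\varphi_b(v_1)=v_2$, $\varphi_a(v_2)=v_3$, and $\varphi_b(v_3)=0$. So $M$ is strongly nilpotent, and the conormal filtration is its composition series.
\end{eg}

Let $M$ be given by the point $x\in R$. We write $\fp\subseteq\fg$, $P\subseteq G$, and $W\subseteq R$ for the sets of elements which preserve all the graded subspaces $J_j$. Then $W$ is a $\fp$-bimodule containing $x$.

\begin{prop}\label{prop:open}
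If $M$ is strongly nilpotent, then $[\fp,x]=W$.
\end{prop}
\begin{proof}
We use induction on the length of the filtration. Choose a graded complement to $J=J_1$ and write
\[
x=\begin{pmatrix}x'&z\\0&x''\end{pmatrix},
\]
where $z$ represents $u$. Let $y\in W$. By induction, the upper left block of $y$ is of the form $[g',x']$ with $g'$ preserving the conormal filtration of $J$. As $C$ is rigid, the lower right block is of the form $[g'',x'']$. Modulo $[\fp,x]$ we may therefore assume that $y$ is concentrated in the upper right block.

By Proposition~\ref{prop:key}(ii), that block equals $bz-zc+hx''-x'h$ for some $b\in\End(J)$, some $c\in\End(C)$, and a graded linear map $h\colon C\to J$. Hence $y=[g,x]$ for $g=\left(\begin{smallmatrix}b&h\\0&c\end{smallmatrix}\right)$. This element lies in $\fp$, since $b$ preserves the conormal filtration of $J$.
\end{proof}

For Dynkin quivers, desingularizations of the following kind were constructed by Reineke \cite{Rei03}.

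\begin{cor}\label{cor:resolution}
Let $k$ be algebraically closed and let $M$ be strongly nilpotent with orbit $\cO\subseteq R$. The $P$-orbit of $x$ is open in $W$, and the action map $G\times^PW\to\overline{\cO}$ is a projective birational morphism from a smooth variety.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:open} the orbit map $P\to W$ is smooth, so its image is open. The vector bundle $G\times^PW$ is closed in $G/P\times R$. Hence it is projective over $R$, with image $\overline{\cO}$. Since $\Aut(M)\subseteq P$, its open $G$-orbit is $G/\Aut(M)$. This maps isomorphically onto $\cO$, because the stabilizer $\Aut(M)$ is open in a linear space and thus smooth.
\end{proof}

\section{Tree modules via open orbits}\label{sec:trees}

We now bring $x$ into normal form one block at a time. The procedure is the standard reduction algorithm for matrix problems, in the version of Belitski\u{\i} \cite{Ser00}; see also \cite{CB90}. The point is that an open orbit rules out the only step at which eigenvalues could appear. We include the full argument.

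\begin{thm}\label{thm:forest}
A strongly nilpotent representation is a direct sum of tree modules.
\end{thm}
\begin{proof}
Let $M$ be strongly nilpotent, with underlying graded space $V$. By a \emph{pattern} we mean the following data:
\begin{itemize}
\item a finite oriented forest with a morphism of quivers to $Q$, and a total order on its nodes;
\item an integer $m_T\geq1$ for each tree $T$ of the forest;
\item identifications $V_i=\bigoplus_v k^{m_{T(v)}}$, where $v$ runs through the nodes over $i$ and $T(v)$ is the tree containing $v$.
\end{itemize}
A pattern defines a point $x^0\in R$, given by identity matrices along the edges and by zero elsewhere. It is a direct sum of tree modules. The algebra $D=\prod_T\Mat_{m_T}(k)\subseteq\fg$ commutes with $x^0$. For an arrow $a$ and nodes $v$ over $sa$ and $w$ over $ta$, we call the corresponding subspace $\Hom(k^{m_{T(v)}},k^{m_{T(w)}})$ of $R$ a \emph{block}. An element of $\fg$ is \emph{lowering} if it maps the summand at each node into the sum of the summands at smaller nodes.

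A \emph{stage} consists of a pattern together with
\begin{itemize}
\item a subalgebra $A=D\oplus U$ of $\fg$, where $U$ consists of lowering elements;
\item a sum of blocks $W\subseteq R$ which is an $A$-bimodule;
\item a point $x\in x^0+W$, isomorphic to $M$, such that $[A,x]=W$.
\end{itemize}
Proposition~\ref{prop:open} provides a stage with $A=\fp$. Its forest has no edges and has one node for each non-zero space $(J_j/J_{j+1})_i$, with deeper layers coming first. In a stage with $W=0$ we have $M\cong x^0$. So it suffices to pass from a stage with $W\neq0$ to one with smaller $W$. Note that we may conjugate $x$ by any unit $g$ of $A$, since $gxg^{-1}=x+[g,x]g^{-1}$.

Number the nodes in increasing order. Choose a block $\beta\subseteq W$, from $v$ to $w$, for which $w-v$ is maximal, and let $W'$ be the sum of the other blocks of $W$. Then $UW+WU\subseteq W'$. So $W'$ is an $A$-bimodule, and $W/W'\cong\beta$ is a simple $D$-bimodule. Let $y\in\beta$ be the component of $x-x^0$. The map
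\[
\delta\colon U\to W/W',\qquad n\mapsto[n,x]\equiv[n,x^0],
\]
is a homomorphism of $D$-bimodules, so it is surjective or zero.

In each case below we conjugate $x$, adjust the pattern so that $x\in x^0+W'$, and put
\[
A'=\{g\in A\mid[g,x]\in W'\}.
\]
This is a subalgebra with $[A',x]=W'$. It only remains to check that $A'$ has the required form.

Suppose first that $\delta$ is surjective. Choose $n\in U$ with $\delta(n)=-y$ and conjugate by $1+n$. This makes $y=0$. The pattern stays the same, and $A'=D\oplus\ker\delta$.

Suppose now that $\delta=0$, and put $S=T(v)$ and $T=T(w)$. Since $[A,x]=W$, the map
\[
D\to\beta,\qquad g\mapsto g_Ty-yg_S,
\]
is surjective. If $S=T$, it would induce a surjective endomorphism of $\Mat_{m_T}(k)$ which kills the identity. So $S\neq T$. Surjectivity also forces $y$ to have maximal rank, since every $g_Ty-yg_S$ maps $\ker y$ into the image of $y$.

Let $m=\min(m_S,m_T)$. Conjugating by a unit of $D$, we turn $y$ into the inclusion of, or the projection onto, the first $m$ coordinates. Then $A'=\{g\in D\mid g_Ty=yg_S\}\oplus U$. If $m_S\leq m_T$, the condition on $g$ reads
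\[
g_T=\begin{pmatrix}g_S&h\\0&*\end{pmatrix},\qquad\text{and otherwise it reads}\qquad g_S=\begin{pmatrix}g_T&0\\h&*\end{pmatrix}.
\]
We replace $S$ and $T$ by two new trees. The first is the union of $S$ and $T$ with a new edge $v\to w$, and has multiplicity $m$. The second is a copy of whichever of $S$ and $T$ has the larger multiplicity, and has multiplicity $|m_S-m_T|$. It is omitted if this number is zero. Each node which has been duplicated is replaced in the total order by its two copies, arranged so that the entry $h$ is lowering. The elements of $U$ remain lowering. Hence $A'$ has the required form for the new pattern, $W'$ is a sum of new blocks, and $x\in x^0+W'$.
\end{proof}

\section{Real roots in characteristic zero}\label{sec:zero}

In this section we show that real root representations are strongly nilpotent in characteristic zero. The first paragraph of the proof is the known lifting of indecomposables to deformed preprojective algebras, due to Crawley-Boevey and Holland \cite{CBH98,CB01}. We apply it to direct powers of $M$ in order to handle several conormal maps at once.

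\begin{prop}\label{prop:zero}
Let $k$ be algebraically closed of characteristic zero and let $d$ be a positive real root. Then $M=M_d(k)$ is strongly nilpotent.
\end{prop}
\begin{proof}
No dimension vector $c$ with $0<c<d$ is proportional to $d$. So there is $\nu\in\Z^{Q_0}$ with $\nu\cdot d=0$ and $\nu\cdot c\neq0$ for all such $c$. Every $\theta\in\End(M)$ is the sum of a scalar and a nilpotent, and hence $\sum_i\nu_i\tr(\theta_i)=0$. The image of $\mu$ is the annihilator of $\ker\partial=\End(M)$, so there is a family $\xi$ with $\mu(\xi)_i=\nu_i\cdot\mathrm{id}$ for all $i$. Let $x$ denote the structure maps of $M$. If a graded subspace of dimension vector $c$ is stable under $x$ and $\xi$, then taking traces gives $\nu\cdot c=0$. Hence $(x,\xi)$ is a simple representation of the doubled quiver.

Fix $n\geq1$, and put $e=\dim\End(M)$ and $\widetilde M=M\otimes k^n$. The group $\Aut(\widetilde M)$ has dimension $n^2e$. It acts by conjugation on the affine space
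\[
\mu^{-1}(\nu)=\xi\otimes1+H(\widetilde M),
\]
which has dimension $n^2(e-1)$ by Lemma~\ref{lem:absolute}. By Schur's lemma the stabilizer of $\xi\otimes1$ is $\GL_n$. Therefore the orbit of $\xi\otimes1$ is dense.

Let $w$ be a monomial in the arrows and the reversed arrows of $Q$, with at least one reversed arrow. By density, the polynomial function
\[
H(\widetilde M)\to k,\qquad\Phi\mapsto\tr w(x\otimes1,\,\xi\otimes1+\Phi),
\]
is constant. Its homogeneous component of degree equal to the number of reversed arrows in $w$ is $\tr w(x\otimes1,\Phi)$, which thus vanishes. The same applies to the powers of $w$. Since the characteristic is zero, $w(x\otimes1,\Phi)$ is nilpotent for all $\Phi\in H(\widetilde M)$.

Now consider a word $\omega$ for $M$. Suppose that it has $n\geq1$ conormal factors, which from left to right are components of $\varphi^{(1)},\dots,\varphi^{(n)}$. Let $w$ be the underlying monomial. Using matrix units $E_{j,j+1}$ with indices modulo $n$, put
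\[
\Phi=\sum_{j=1}^n\varphi^{(j)}\otimes E_{j,j+1}\in H(M)\otimes\Mat_n(k)=H(\widetilde M).
\]
Then $w(x\otimes1,\Phi)$ is block diagonal, and its first diagonal block is $\omega$. So $\omega$ is nilpotent. A word without conormal factors is nilpotent as well. Indeed, $\lambda x\cong x$ for all $\lambda\in k^\times$ by Theorem~\ref{thm:kac}, so its eigenvalues vanish.

Thus the words form a semigroup of nilpotent matrices. By Levitzki's theorem (see \cite[\S2.1]{RR00}), such a semigroup can be simultaneously put into strictly triangular form. Hence all words of length $\sum_id_i$ vanish.
\end{proof}

\begin{cor}\label{cor:rational}
For every positive real root $d$ there is a lattice $T$ over $\Z$ of dimension vector $d$ such that $T\otimes\Q$ is indecomposable.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:zero} and Theorem~\ref{thm:forest}, $M_d(\C)$ is given by matrices with entries $0$ and $1$.
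\end{proof}

\section{Endomorphisms via linear sections}\label{sec:sections}

Fix a positive real root $d$. For algebraically closed $k$, the dimension of $\End M_d(k)$ depends only on the characteristic of $k$, by Lemma~\ref{lem:absolute}. We denote it by $e_0$ or $e_p$. The aim of this section is to prove that $e_p\leq e_0$.

The orbit $\cO_k\subseteq R$ of $M_d(k)$ is stable under scaling, and its codimension is $\dim\End M_d(k)-1$. We detect this codimension by the Euler characteristics of general linear sections. (For the relation of these numbers to Chern classes, compare \cite{Alu13}.) Let $N=\dim R$. We assume that $d$ is not a simple root, so that $0\notin\cO_k$.

Let $\bi=(i_1,\dots,i_m)$ be a sequence in which each vertex $i$ occurs $d_i$ times. Let $\Fl_\bi$ be the variety of complete flags of graded subspaces of $V$ whose $j$-th subquotient sits at $i_j$. The pairs $(F,x)$ such that $x$ preserves $F$ form a subbundle $\mathcal{W}_\bi\subseteq\Fl_\bi\times R$. Its projectivization $X_\bi$, possibly empty, is smooth and projective over $\Z$ and comes with a map
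\[
\pi_\bi\colon X_\bi\to\PP(R).
\]
The fiber over $[x]$ is the variety $\Fl_\bi(x)$ of composition series of $x$ of type $\bi$.

In positive characteristic, Bertini's theorem fails for general morphisms. It does hold for these.

\begin{lem}\label{lem:bertini}
Let $k$ be algebraically closed and $1\leq r\leq N$. For a general linear subspace $L\subseteq R$ of dimension $r$, the map $\pi_\bi$ is transversal to $\PP(L)$. The $\ell$-adic Euler characteristic $\chi_\bi(r)$ of $\pi_\bi^{-1}\PP(L)$ is independent of $k$ and $\ell$.
\end{lem}
\begin{proof}
Let $\Lambda_d\subseteq R\times R^*$ be the set of pairs $(x,\varphi)$ with $\varphi\in H(x)$ which preserve a common complete graded flag. This is Lusztig's nilpotent variety, and $\dim\Lambda_d\leq N$ in every characteristic \cite[\S12]{Lus91}. We recall the inductive argument. For each point there is a vertex $i$ at which the incoming maps of the doubled quiver span a subspace $V'\subset V_i$ of codimension $c>0$. Let $\sigma$ be the total dimension of their sources, and let $d'$ be obtained from $d$ by subtracting $c$ at $i$. The point is determined by $V'$, by a point of $\Lambda_{d'}$, and by the outgoing maps on a complement of $V'$. The relation at $i$ forces the latter to take values in a subspace of dimension $\sigma-(d_i-c)$. Altogether this gives dimension at most $c(d_i-c)+(N-c\sigma)+c(\sigma-d_i+c)=N$.

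The image of the differential of $\mathcal{W}_\bi\to R$ at $(F,x)$ is $W_F+[\fg,x]$, where $W_F$ is the fiber of $\mathcal{W}_\bi$ over $F$. If transversality fails at this point, then some non-zero $\varphi\in R^*$ annihilates $L$, $W_F$, and $[\fg,x]$. The last two conditions say that $\varphi$ preserves $F$ and lies in $H(x)$. So $(x,\varphi)\in\Lambda_d$ and $x\in L\subseteq\ker\varphi$.

The pairs $([x],[\varphi])$ coming from $\Lambda_d$ form a set of dimension at most $N-2$. For each such pair, the subspaces $L$ with $x\in L\subseteq\ker\varphi$ form a set which is empty or of dimension
\[
(r-1)(N-1-r)=r(N-r)-(N-1).
\]
Thus the bad subspaces form a set of dimension less than $r(N-r)$, the dimension of the Grassmannian.

For a transversal $L$, the preimage is smooth and projective, so its Euler characteristic is the degree of its top Chern class. If $h$ is the pullback of the hyperplane class, this degree is
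\[
\int_{X_\bi}c(TX_\bi)\Bigl(\frac{h}{1+h}\Bigr)^{N-r}.
\]
Such intersection numbers are constant in the smooth projective family $X_\bi$ over $\Z$.
\end{proof}

Consider the free associative ring on generators $E_i$, $i\in Q_0$, and put $E_\bi=E_{i_1}\cdots E_{i_m}$. We need the following theorem of Schofield, which is included in \cite[\S10]{Lus91}; see also \cite{Hen24}. Let $\mathfrak{n}$ be the positive part of the complex Kac--Moody algebra of the graph of $Q$.

\begin{thm}\label{thm:schofield}
Sending $E_\bi$ to the function $x\mapsto\chi(\Fl_\bi(x))$ defines an injective linear map from the degree $d$ part of $U(\mathfrak n)$ to the constructible functions on $R(\C)$.
\end{thm}

Since $d$ is a root, some iterated commutator of the $E_i$ of degree $d$ is non-zero in $\mathfrak n$. We fix one and expand it in the free ring as $\sum_\bi c_\bi E_\bi$ with $c_\bi\in\Z$. The next lemma is the usual argument that commutators in Hall algebras are supported on indecomposables.

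\begin{lem}\label{lem:lie}
Let $x\in R$ be decomposable. Over $\C$ we have $\sum c_\bi\,\chi(\Fl_\bi(x))=0$. Over $\F_q$, the integer $\sum c_\bi\,|\Fl_\bi(x)(\F_q)|$ is divisible by every prime $\ell$ dividing $q-1$.
\end{lem}
\begin{proof}
Write $x=x'\oplus x''$ with non-zero summands. Let $\C^\times$, respectively the group of $\ell$-th roots of unity in $\F_q$, act by scaling $x'$. Passing to fixed points preserves the Euler characteristic, respectively the number of points modulo $\ell$. The fixed composition series are the shuffles of a composition series of $x'$, of some type $\bi'$, with one of $x''$, of some type $\bi''$. In our sum, the pair $(\bi',\bi'')$ is therefore weighted by the coefficient of $E_{\bi'}\otimes E_{\bi''}$ in $\Delta(\sum c_\bi E_\bi)$, where $\Delta$ is the coproduct for which the $E_i$ are primitive. This coefficient is zero, since iterated commutators are primitive.
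\end{proof}

\begin{prop}\label{prop:inequality}
For every prime $p$ we have $e_p\leq e_0$.
\end{prop}
\begin{proof}
We have $1\leq e_0\leq N$, since $\cO_\C$ has positive dimension. Put $\kappa=\sum_\bi c_\bi\,\chi_\bi(e_0)$.

We first compute $\kappa$ over $\C$. By Theorem~\ref{thm:schofield} and Lemma~\ref{lem:lie}, the function $x\mapsto\sum c_\bi\,\chi(\Fl_\bi(x))$ is a non-zero constant $c$ on $\cO_\C$ and vanishes elsewhere. For a general $L$ of dimension $e_0$, the set $\PP(L)\cap\PP(\cO_\C)$ is finite and non-empty. Integrating over $\PP(L)$ with respect to the Euler characteristic gives
\[
\kappa=c\cdot|\PP(L)\cap\PP(\cO_\C)|\neq0 .
\]

Now let $k=\overline{\F}_p$ and suppose that $e_p>e_0$. Then a general $L$ of dimension $e_0$ is disjoint from $\cO_k$. Fix such an $L$ which satisfies Lemma~\ref{lem:bertini} for all $\bi$, and put $Y_\bi=\pi_\bi^{-1}\PP(L)$. Let $\ell\neq p$ be a prime not dividing $\kappa$. Choose a finite field $\F_q$ over which $L$ is defined. After a finite extension we may assume that $\ell$ divides $q-1$ and that Frobenius acts as the identity on the finite groups $H^*(Y_\bi,\Z_\ell)/\ell$. The Grothendieck--Lefschetz trace formula then gives
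\[
\kappa\equiv\sum_\bi c_\bi\,|Y_\bi(\F_q)|=\sum_{[x]\in\PP(L)(\F_q)}\ \sum_\bi c_\bi\,|\Fl_\bi(x)(\F_q)|\pmod\ell .
\]
No $x$ in this sum lies in $\cO_k$. By Lemma~\ref{lem:absolute}, each of them is decomposable over $\F_q$. So $\ell$ divides $\kappa$ by Lemma~\ref{lem:lie}, a contradiction.
\end{proof}

For a simple root the inequality is trivial.

\section{Real root representations over fields and over the integers}\label{sec:main}

To go from characteristic zero to characteristic $p$ we need lattices with indecomposable reduction. They are provided by a variant of a lemma of Ribet \cite[\S2]{Rib76}.

\begin{lem}\label{lem:ribet}
Let $X$ be an indecomposable representation over $\Q_p$. Let $L$ be a $\Z_p$-lattice spanning $X$ for which $\dim\End(L/p)$ is minimal. Then $L/p$ is indecomposable.
\end{lem}
\begin{proof}
Suppose that $L/p=A\oplus B$ with non-zero summands. Lift this decomposition at each vertex and write the structure maps as
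\[
x=\begin{pmatrix}x'&y\\z&x''\end{pmatrix},\qquad y\equiv z\equiv0\pmod p .
\]
Assume that $p^r$ divides $y$, where $r\geq1$. Conjugation by $\mathrm{diag}(p^{-r},1)$ gives another lattice in $X$. Its reduction is the extension $E$ of $B$ by $A$ with cocycle $p^{-r}y$. If this extension did not split, we would have
\[
\dim\End(E)\leq\dim\Hom(A\oplus B,E)<\dim\End(A\oplus B),
\]
contrary to minimality. So $p^{-r}y\equiv x'h-hx''\pmod p$ for some $h$. Conjugating $x$ by $\left(\begin{smallmatrix}1&p^rh\\0&1\end{smallmatrix}\right)$ makes $y$ divisible by $p^{r+1}$, and changes neither $z$ nor the reduction of $x$.

These conjugations converge, so we can achieve $y=0$. By symmetry we can then achieve $z=0$ without changing $y$. Hence $X$ is decomposable, a contradiction.
\end{proof}

\begin{thm}\label{thm:end}
Let $d$ be a positive real root. Over every field $k$ there is a unique indecomposable representation $M_d(k)$ of dimension vector $d$, and the dimension of $\End M_d(k)$ does not depend on $k$.
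\end{thm}
\begin{proof}
Let $T$ be as in Corollary~\ref{cor:rational}. By Lemma~\ref{lem:ribet}, for each prime $p$ there is a lattice $L$ spanning $T\otimes\Q_p$ such that $L/p$ is indecomposable. Together with Lemma~\ref{lem:absolute} this gives existence and uniqueness over all fields. The rank of \eqref{eq:partial} can only drop modulo $p$, so $e_p\geq e_0$. Equality follows from Proposition~\ref{prop:inequality}.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $d$ be a positive real root and let $k$ be any field.
\begin{enumerate}
\item The representation $M_d(k)$ is a tree module.
\item It is strongly nilpotent. In particular, it has a canonical filtration with rigid subquotients.
\item If $k$ is algebraically closed, then the general representation preserving this filtration is isomorphic to $M_d(k)$, and $G\times^PW$ is a desingularization of the orbit closure.
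\end{enumerate}
\end{thm}
\begin{proof}
By Theorem~\ref{thm:forest} and Corollary~\ref{cor:resolution} it suffices to prove (ii). The formation of $H(M)$ commutes with field extensions, and words are multilinear in their conormal factors. So strong nilpotency is unaffected by field extensions. Characteristic zero is thus covered by Proposition~\ref{prop:zero}, and it remains to consider $k=\F_p$.

Let $L$ be a $\Z_p$-lattice with $L\otimes\Q_p\cong M_d(\Q_p)$ and $L/p\cong M_d(\F_p)$, as in the preceding proof. Being a cokernel, $\Ext^1(L,L)$ commutes with base change. By Theorem~\ref{thm:end} it has dimension $e_0-1$ over both $\Q_p$ and $\F_p$, so it is free. Dualizing, we see that every conormal map of $L/p$ lifts to a conormal map of $L$. Hence every word for $L/p$ is the reduction of a word for $L$ of the same length. Long words for $L$ vanish, since they vanish over $\Q_p$.
\end{proof}

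\begin{rmk}
The tree in (i) may depend on the characteristic, because the reduction in \S\ref{sec:trees} tests whether certain coefficients vanish. The next theorem shows that a single set of integral matrices works for all fields, but we do not claim that these matrices form a tree.
\end{rmk}

\begin{thm}\label{thm:integral}
Let $d$ be a positive real root. Up to isomorphism there is a unique lattice $M_d$ over $\Z$ such that $M_d\otimes k\cong M_d(k)$ for all fields $k$. The group $\Ext^1(M_d,M_d)$ is free, and there is a ring homomorphism $\varepsilon\colon\End(M_d)\to\Z$ with nilpotent kernel.
\end{thm}
\begin{proof}
Let $T$ be as in Corollary~\ref{cor:rational}. For almost all $p$ we have $\dim\End(T/p)=e_0$. This is the least possible value, so $T/p$ is indecomposable by Lemma~\ref{lem:ribet}. At each of the remaining primes choose a lattice spanning $T\otimes\Q_p$ with indecomposable reduction. Let $M_d\subseteq T\otimes\Q$ be the lattice which has these completions and agrees with $T$ at all other primes. It has the required specializations.

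By Lemma~\ref{lem:absolute}, an endomorphism of $M_d\otimes\Q$ has a single eigenvalue, which is rational. This defines a ring homomorphism $\varepsilon\colon\End(M_d\otimes\Q)\to\Q$ with nilpotent kernel. It takes integral values on $\End(M_d)$.

Let $M'$ be any lattice with the same specializations. By Theorem~\ref{thm:end}, the map \eqref{eq:partial} for the pair $(M_d,M')$ has the same rank over all prime fields. So its cokernel $\Ext^1(M_d,M')$ is free, and its kernel $\Hom(M_d,M')$ commutes with base change. Identify $M'\otimes\Q$ with $M_d\otimes\Q$, and choose $g\colon M_d\to M'$ such that $\varepsilon(g)$ generates the cyclic group $\varepsilon(\Hom(M_d,M'))\subseteq\Q$.

For each prime $p$, an isomorphism $M_d/p\cong M'/p$ lifts to a homomorphism $g_p\colon M_d\to M'$, which is invertible over $\Z_{(p)}$. Write $g=g_pb$ with $b\in\End(M_d)\otimes\Z_{(p)}$. By the choice of $g$, the element $\varepsilon(b)$ is a unit of $\Z_{(p)}$, so $b$ is invertible. Thus $g$ is an isomorphism locally at every prime, and hence an isomorphism.
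\end{proof}

\section{Abstract representation theory for real roots}\label{sec:stable}

In this final section we pass from the integers to arbitrary stable coefficients. Let $\cC$ be a stable $\infty$-category, and let $\cC^Q$ be the $\infty$-category of functors from the free category on $Q$ to $\cC$. If $\cC$ is complete and cocomplete, then $\Ho(\cC^Q)$ is the category of coherent $Q$-shaped diagrams in its homotopy derivator, as studied in \cite{GS16}. We write $[-,-]$ for morphisms in homotopy categories. An object is called \textbf{indecomposable} if it is non-zero and has no idempotent endomorphisms other than $0$ and $1$.

As the shape is free, an object of $\cC^Q$ is specified by its values on vertices and arrows. For the same reason there is a fiber sequence of mapping spectra
\begin{equation}\label{eq:fiber}
\map(A,B)\to\prod_i\map(A_i,B_i)\to\prod_a\map(A_{sa},B_{ta}).
\end{equation}
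The integral matrices of $M_d$ thus define a diagram $\MM_d$ of finite spectra, whose value at $i$ is a wedge of $d_i$ copies of the sphere spectrum. Every stable $\infty$-category is tensored over finite spectra. We therefore obtain an exact functor
\[
\MM_d\otimes-\colon\cC\to\cC^Q,
\]
which is natural with respect to exact functors in $\cC$.

\begin{thm}\label{thm:stable}
Let $d$ be a positive real root and let $\cC$ be a stable $\infty$-category. For $X,Y\in\cC$ there is a natural exact sequence
\[
0\to\Ext^1(M_d,M_d)\otimes[\Sigma X,Y]\to[\MM_d\otimes X,\MM_d\otimes Y]\to\End(M_d)\otimes[X,Y]\to0 .
\]
The functor $\MM_d\otimes-$ is faithful on homotopy categories. The object $\MM_d\otimes X$ is indecomposable if and only if $X$ is, and $\MM_d\otimes X\simeq\MM_d\otimes Y$ if and only if $X\simeq Y$.
\end{thm}
\begin{proof}
Take $A=\MM_d\otimes X$ and $B=\MM_d\otimes Y$ in \eqref{eq:fiber}. On homotopy groups, the second map is the tensor product of the integral map \eqref{eq:partial} with $\pi_*\map(X,Y)$. The cokernel of \eqref{eq:partial} is free by Theorem~\ref{thm:integral}, so its kernel and cokernel commute with all tensor products. This gives the exact sequence.

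Composing its surjection with $\varepsilon$, we obtain maps
\[
\rho\colon[\MM_d\otimes X,\MM_d\otimes Y]\to[X,Y].
\]
They respect composition and satisfy $\rho(\MM_d\otimes f)=f$. This proves faithfulness and the statement about isomorphism classes.

For the remaining claim it suffices to show that the kernel of $\rho$ is nilpotent when $X=Y$. As $\ker\varepsilon$ is nilpotent, we only need that two maps $f\colon A\to B$ and $g\colon B\to C$ in $\Ho(\cC^Q)$ which vanish at each vertex have zero composite. By \eqref{eq:fiber}, $f$ is the image of an element of $\prod_a[\Sigma A_{sa},B_{ta}]$ under the connecting map. This element is killed by $g$, and the connecting map is natural in $B$. Hence $gf=0$.
\end{proof}

In particular, every real root has an associated indecomposable representation for each indecomposable complex of modules over a ring, complex of sheaves on a scheme, or module over a ring spectrum. The diagram which induces all of them is unique in the following sense.

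\begin{cor}
Let $A$ be a $Q$-shaped diagram of finite spectra and let $d$ be a positive real root. Suppose that for every prime field $k$ the homology $H_*(A;k)$ is concentrated in degree zero and is indecomposable of dimension vector $d$. Then $A\simeq\MM_d$.
\end{cor}
\begin{proof}
The integral homology of each $A_i$ is free and concentrated in degree zero, so $A_i$ is a wedge of copies of the sphere spectrum. By Theorem~\ref{thm:integral} there is an isomorphism of lattices $H_0(A;\Z)\cong M_d$. It gives an isomorphism of the underlying diagrams in the homotopy category of spectra. By \eqref{eq:fiber} this lifts to a map $A\to\MM_d$, which is an equivalence at each vertex.
\end{proof}

\begin{thebibliography}{DJW21}

\bibitem[Alu13]{Alu13}
P.~Aluffi. Euler characteristics of general linear sections and polynomial Chern classes. \emph{Rend. Circ. Mat. Palermo}, 62:3--26, 2013.

\bibitem[BGP73]{BGP73}
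I.~N. Bern\v{s}te\u{\i}n, I.~M. Gel$'$fand, and V.~A. Ponomarev. Coxeter functors, and Gabriel's theorem. \emph{Uspehi Mat. Nauk}, 28(2):19--33, 1973.

\bibitem[CB90]{CB90}
W.~Crawley-Boevey. Matrix problems and Drozd's theorem. In \emph{Topics in algebra, Part 1}, Banach Center Publ. 26, pages 199--222, 1990.

\bibitem[CB96]{CB96}
W.~Crawley-Boevey. Rigid integral representations of quivers. In \emph{Representation theory of algebras}, CMS Conf. Proc. 18, pages 155--163, 1996.

\bibitem[CB01]{CB01}
W.~Crawley-Boevey. Geometry of the moment map for representations of quivers. \emph{Compositio Math.}, 126:257--293, 2001.

\bibitem[CBH98]{CBH98}
W.~Crawley-Boevey and M.~P. Holland. Noncommutative deformations of Kleinian singularities. \emph{Duke Math. J.}, 92:605--635, 1998.

\bibitem[DJW21]{DJW21}
T.~Dyckerhoff, G.~Jasso, and T.~Walde. Generalised BGP reflection functors via the Grothendieck construction. \emph{Int. Math. Res. Not.}, 2021. arXiv:1901.06993.

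\bibitem[Gab72]{Gab72}
P.~Gabriel. Unzerlegbare Darstellungen. I. \emph{Manuscripta Math.}, 6:71--103, 1972.

\bibitem[G\v{S}16]{GS16}
M.~Groth and J.~\v{S}\v{t}ov\'{\i}\v{c}ek. Tilting theory for trees via stable homotopy theory. \emph{J. Pure Appl. Algebra}, 220, 2016. arXiv:1402.6984.

\bibitem[G\v{S}18]{GS18}
M.~Groth and J.~\v{S}\v{t}ov\'{\i}\v{c}ek. Abstract tilting theory for quivers and related categories. \emph{Ann. K-Theory}, 3, 2018. arXiv:1512.06267.

\bibitem[Hen24]{Hen24}
L.~Hennecart. Geometric realisations of the unipotent enveloping algebra of a quiver. \emph{Adv. Math.}, 441, 2024.

\bibitem[Kac80]{Kac80}
V.~G. Kac. Infinite root systems, representations of graphs and invariant theory. \emph{Invent. Math.}, 56:57--92, 1980.

\bibitem[Kac82]{Kac82}
V.~G. Kac. Infinite root systems, representations of graphs and invariant theory. II. \emph{J. Algebra}, 78:141--162, 1982.

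\bibitem[Lus91]{Lus91}
G.~Lusztig. Quivers, perverse sheaves, and quantized enveloping algebras. \emph{J. Amer. Math. Soc.}, 4:365--421, 1991.

\bibitem[RR00]{RR00}
H.~Radjavi and P.~Rosenthal. \emph{Simultaneous triangularization}. Universitext. Springer, 2000.

\bibitem[Rei03]{Rei03}
M.~Reineke. Quivers, desingularizations and canonical bases. In \emph{Studies in memory of Issai Schur}, Progr. Math. 210, pages 325--344. Birkh\"auser, 2003.

\bibitem[Rib76]{Rib76}
K.~A. Ribet. A modular construction of unramified $p$-extensions of $\Q(\mu_p)$. \emph{Invent. Math.}, 34:151--162, 1976.

\bibitem[Rin80]{Rin80}
C.~M. Ringel. Reflection functors for hereditary algebras. \emph{J. London Math. Soc. (2)}, 21:465--479, 1980.

\bibitem[Rin98]{Rin98}
C.~M. Ringel. Exceptional modules are tree modules. \emph{Linear Algebra Appl.}, 275/276:471--493, 1998.

\bibitem[Rin02]{Rin02}
C.~M. Ringel. Combinatorial representation theory: history and future. In \emph{Representations of algebras, Vol. I}, pages 122--144. Beijing Normal Univ. Press, 2002.

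\bibitem[S\'an25]{San25}
\'A.~S\'anchez. Abstract representation theory via coherent Auslander--Reiten diagrams. arXiv:2511.02731, 2025.

\bibitem[Sch92]{Sch92}
A.~Schofield. The field of definition of a real representation of a quiver $Q$. \emph{Proc. Amer. Math. Soc.}, 116:293--295, 1992.

\bibitem[Ser00]{Ser00}
V.~V. Sergeichuk. Canonical matrices for linear matrix problems. \emph{Linear Algebra Appl.}, 317:53--102, 2000.

\bibitem[Wei12]{Wei12}
T.~Weist. Tree modules. \emph{Bull. Lond. Math. Soc.}, 44:882--898, 2012.

\bibitem[Wie08]{Wie08}
M.~Wiedemann. Quiver representations of maximal rank type and an application to representations of a quiver with three vertices. \emph{Bull. Lond. Math. Soc.}, 40:479--492, 2008.

\bibitem[Wie09]{Wie09}
M.~Wiedemann. A remark on the constructibility of real root representations of quivers using universal extension functors. \emph{J. Algebra}, 321, 2009.

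\end{thebibliography}

\end{document}
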